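\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\fl}[1]{\mathrm{Fl}_{#1}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\se}{\mathsf{e}}

\title[Schubert positivity for all Springer fiber components]{Broken lines and Schubert cycle positivity for all type $A$ Springer fiber components}
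\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a combinatorially nonnegative rule for the Schubert cycle expansion of every irreducible component of every type $A$ Springer fiber. This answers Springer's question in type $A$, extending the positivity theorem of Spink and Tewari from two-row partitions to all partitions.

Each coefficient is identified first with a count of rational curves in a Schubert cell, and then with a weighted count of tuples of broken lines in a cluster scattering diagram. We refine the rule to a count of objects that can be recognized in polynomial time, so the coefficients lie in $\#\mathsf{P}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $B\subset\GL_n$ be the group of invertible upper triangular complex matrices, and regard $\fl{n}=\GL_n/B$ as the variety of complete flags $V_\bullet$ in $\CC^n$. A nilpotent matrix $x$ of Jordan type $\lambda$ has the \emph{Springer fiber}
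\[
\mathcal B_\lambda\coloneqq\{V_\bullet\in\fl n\mid xV_i\subset V_i\text{ for all }i\}.
\]
Spaltenstein \cite{Spa76} labelled its irreducible components $\mathcal B_T$ by the standard Young tableaux $T$ of shape $\lambda$. At a general point of $\mathcal B_T$, the Jordan type of $x$ on $\CC^n/V_p$ is the shape filled by the entries $1,\dots,n-p$ of $T$. Every component has dimension $\sum(i-1)\lambda_i$, and its class expands in the Schubert cycles $X^w=\overline{BwB}/B$ as
\[
[\mathcal B_T]=\sum_{\ell(w)=\dim\mathcal B_\lambda}h^T_w\,[X^w],\qquad h^T_w=\int_{\mathcal B_T}\mathfrak S_w\in\NN .
\]
Springer asked for these coefficients. In the formulation of Spink--Tewari \cite[Question 1.5(2)]{ST26a}, the problem is to compute them by a combinatorially nonnegative algorithm. We do this for all $T$ and $w$. Earlier work covers the following cases.

\begin{enumerate}
\item \textit{Hooks and Richardson tableaux.} G\"uemes \cite{Gu89} treated hook shapes. Spink--Tewari \cite{ST25} treated all components that are Richardson varieties, which were classified by Karp--Precup \cite{KP25}.
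\item \textit{Two rows.} For $\lambda=(n-k,k)$, Spink--Tewari \cite[Theorem 6.1]{ST26a} showed that $h^T_w$ counts certain reduced words of $w$, as conjectured by Precup and Sabando-Alvarez \cite{PSA26}. This is the closest predecessor of our result.
\item \textit{Richardson varieties.} Nonnegative formulas for all Schubert structure constants were recently given by Spink--Tewari \cite{ST26b}, Lam \cite{Lam26} and Hodges--Yin \cite{HY26}; the last of these proves membership in $\#\mathsf P$. They apply to the Levi--Richardson classes of \cite{ST26a}, which are nonnegative combinations of the $[\mathcal B_T]$. Recovering an individual $[\mathcal B_T]$ from those classes introduces signs in general.
\end{enumerate}

\subsection{The rule}\label{subsec:rule}
Fix $T$ of shape $\lambda\ne(1^n)$, the excluded fiber being $\fl n$, and fix $w$ with $\ell(w)=\dim\mathcal B_\lambda$. Pad $\lambda$ with zeros and put
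\[
v\coloneqq w^{-1}w_\circ,\qquad L\coloneqq\ell(v),\qquad \alpha_i\coloneqq\lambda_1+\dots+\lambda_i-i\quad(1\le i<n).
\]
The $\alpha_i$ are positive and sum to $L$. We write $[i]=\{1,\dots,i\}$, and $e_1,\dots,e_L$ for the standard basis of $\ZZ^L$. A vector of $\RR^L$ is \emph{generic} if its coordinates are linearly independent over $\QQ$.

\smallskip
\noindent\textit{The data of $w$.} Choose a reduced word $v=s_{i_1}\cdots s_{i_L}$. Put $v_j=s_{i_1}\cdots s_{i_j}$, and call $S_j=v_j[i_j]$ the $j$th \emph{chamber set}. The index $j$ is \emph{mutable} if the letter $i_j$ occurs again, in which case $j^+$ is its next occurrence. Otherwise $j$ is \emph{frozen}. Let $J$ be the set of mutable indices, and $j(i)$ the last occurrence of the letter $i$.

Take variables $A_1,\dots,A_L$. Let $A(i,j)$ be $A_k$ for the last $k\le j$ with $i_k=i$, or $1$ if there is none. Define
\begin{equation}\label{eq:tX}
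t_j\coloneqq\frac{A(i_j-1,j)\,A(i_j+1,j)}{A(i_j,j-1)\,A_j},\qquad
X_j\coloneqq\begin{cases}t_j/t_{j^+}&j\in J,\\ t_j&j\notin J.\end{cases}
\end{equation}
Write $X_j=\prod_kA_k^{b_{jk}}$, and set $\langle m,Q\rangle\coloneqq\sum_{j,k}m_jb_{jk}Q_k$. This form determines a cluster scattering diagram in $\RR^L$. For $P\in\ZZ^L$ and generic $Q$, the \emph{theta function} $\vartheta_{P,Q}$ is the generating series, with nonnegative integer coefficients, of broken lines with initial exponent $P$ and endpoint $Q$ (Section~\ref{subsec:scattering}).

\smallskip
\noindent\textit{The data of $T$.} We attach an integer $a_S$ to each $S\subset[n]$. If $S=[p]\cup\{q+1,\dots,n\}$ with $p\le q$, then
\begin{equation}\label{eq:aS}
a_S\coloneqq\#\{\text{entries $\le n-p$ in the first $n-q$ rows of $T$}\}-(n-q).
\end{equation}
The other values are determined by the tropical Pl\"ucker relations
\begin{equation}\label{eq:plucker}
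a_{Rj}+a_{Rik}=\max(a_{Ri}+a_{Rjk},\ a_{Rk}+a_{Rij})\qquad(i<j<k\text{ not in }R),
\end{equation}
where juxtaposition denotes union.

\begin{thm}[{Section~\ref{sec:main}}]\label{thm:main}
If $a_{v[i]}\neq\alpha_i$ for some $i$, then $h^T_w=0$. Otherwise let $P_0=-(a_{S_1},\dots,a_{S_L})$, and let $P_1,\dots,P_L$ list the vectors $e_{j(i)}$, with $e_{j(i)}$ repeated $\alpha_i$ times. Then for every generic $\omega\in\RR^L$,
\[
h^T_w=\sum_{\mathbf m}\ \bigl|\det(m_1,\dots,m_L)\bigr|\ \prod_{k=0}^L\,[z^{m_k}]\,\vartheta_{P_k,Q(\mathbf m)} .
\]
The sum is over the finitely many $\mathbf m=(m_0,\dots,m_L)$ such that $m_k\in P_k+\NN^J$, $\sum m_k=0$, and $m_1,\dots,m_L$ are linearly independent. The point $Q(\mathbf m)$ is the unique solution of $\langle m_k,Q\rangle=\omega_k$ for $1\le k\le L$.
\end{thm}

Example~\ref{eg:running} evaluates this sum in a small case. By \cite[Theorem 4.1]{ST26a}, the same rule expands every Joseph polynomial into Schubert degree polynomials.

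\subsection{Combinatorial nonnegativity}
The scattering diagram is defined by a consistency condition, so one may ask whether Theorem~\ref{thm:main} hides subtractions. We replace its walls by explicit sets of labelled trees and obtain a counting rule in the complexity-theoretic sense.

\begin{thm}[{Section~\ref{sec:sharpP}}]\label{thm:sharpP}
The function $(T,w)\mapsto h^T_w$ lies in $\#\mathsf P$. That is, $h^T_w$ is the number of elements of an explicit set of strings, whose length is polynomial in $n$ and whose membership can be tested in deterministic polynomial time.
\end{thm}

\subsection{Rational curves}
The proofs follow the chain
\[
h^T_w\xrightarrow{\ \S\ref{sec:curves}\ }\text{curves in }BvB/B\xrightarrow{\ \S\ref{sec:counting},\,\S\ref{sec:main}\ }\text{broken lines}\xrightarrow{\ \S\ref{sec:sharpP}\ }\text{labelled trees}.
\]
A nilpotent matrix $x$ and a flag $E$ give a rational curve $(1-ux)^{-1}E$ in $\fl n$. If a flag $F$ is preserved by $x$, the affine part of this curve stays in a single Schubert cell of $F$. The component of the Springer fiber containing $F$ is recorded by the pole of the curve at $u=\infty$. We specify the curve by $L$ poles and $L$ residues. When the residues have rationally independent valuations, a reciprocity law forces all solutions into generic tropical position, where they can be counted.

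\begin{rem}
Several ingredients come from earlier work.
\begin{enumerate}
\item[(a)] The description of orbital varieties as Mirkovi\'c--Vilonen cycles is known; see Dranowski \cite{Dra}. Lemma~\ref{lem:orbit} is a matrix form of results of Finkelberg--Kuznetsov--Markarian--Mirkovi\'c \cite{FKMM} and Braverman--Finkelberg \cite{BF14}.
\item[(b)] That broken lines count rational curves is due to Keel--Yu \cite{KY23}. Theorem~\ref{thm:curves} is a version of their gluing and comparison theorems. We prove it in our coordinates, following their strategy.
\item[(c)] Hodges--Yin \cite{HY26} count the points of a Schubert intersection by valuations with determinant weights, and Section~\ref{sec:main} borrows this idea. The conditions $\langle m_k,Q\rangle=\omega_k$ are analogous to the moment conditions used by Mikhalkin \cite{Mik17}.
\item[(d)] Section~\ref{sec:sharpP} combines flow trees, as in Arg\"uz--Bousseau \cite{AB22}, with the collection process of P.~Hall \cite{Hall}.
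\end{enumerate}
\end{rem}

\section{Preliminaries}

Let $U$ and $U^-$ be the upper and lower unitriangular groups, and $\mathfrak n$ the Lie algebra of $U$. For $S\subset[n]$, let $\se_S$ be the wedge of the standard basis vectors $\se_i\in\CC^n$ with $i\in S$.

\subsection{Orbital varieties and pole orders}
The conjugacy class $\mathbb O_\lambda$ of Jordan type $\lambda$ has dimension $2L$. The \emph{orbital variety} $\mathcal O_T$ is the closure of the set of $x\in\mathfrak n$ whose Jordan types on the quotients $\CC^n/\langle\se_1,\dots,\se_p\rangle$ are those prescribed by $T$. It is irreducible, $B$-stable and of dimension $L$. For $x\in\mathbb O_\lambda$, a flag $gB$ lies in the component $\mathcal B_T$ of the Springer fiber of $x$ exactly when $g^{-1}xg\in\mathcal O_T$ \cite{Spa77}.

Put $\mathcal K=\CC((u^{-1}))$ and $\mathcal R=\CC[[u^{-1}]]$. The Smith normal form of $u^{-1}-x$ gives the following.

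\begin{fact}\label{fact:minors}
If $x$ is nilpotent of type $\mu$, the elementary divisors of $1-ux$ over $\mathcal R$ are the $u^{1-\mu_j}$. In particular, the largest degree of an $i\times i$ minor of $(1-ux)^{-1}$ is $\mu_1+\dots+\mu_i-i$.
\end{fact}

Each left or right coset of $U(\mathcal R)$ in $U(\mathcal K)$ contains a unique element of $\mathcal N\coloneqq\{g\in U(\CC[u])\mid g(0)=1\}$. For $g\in U(\mathcal K)$, let $a_S(g)$ be the order of the pole of $g\se_S$ at $u=\infty$. It depends only on $U(\mathcal R)g$. Extend our reduced word for $v$ to one for $w_\circ$, so that $v_j$ and $S_j$ are defined for all $j\le\binom n2$.

\begin{thm}[{Kamnitzer \cite[Theorems 3.1, 4.2, 4.5]{Kam10}}]\label{thm:kam}
Prescribe the values of all the functions $a_{S_j}$. The resulting subset of $\mathcal N$, if nonempty, is irreducible of dimension $\sum_i a_{w_\circ[i]}$. The general values of the functions $a_S$ on it satisfy \eqref{eq:plucker}.
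\end{thm}

\begin{cor}\label{cor:kam}
For general $x\in\mathcal O_T$ we have $a_S((1-ux)^{-1})=a_S$ for all $S$. Conversely, if $g\in U(\mathcal K)$ has $a_{S_j}(g)=a_{S_j}$ for all $j\le\binom n2$, then $g\in U(\mathcal R)(1-ux)^{-1}$ for some $x\in\mathcal O_T$.
\end{cor}
\begin{proof}
Let $S=[p]\cup\{q+1,\dots,n\}$. The $B$-orbit of $\se_S$ spans $\se_{[p]}\wedge\bigwedge^{n-q}\CC^n$, and $\mathcal O_T$ is $B$-stable. So Fact~\ref{fact:minors}, applied on the quotient by $\langle\se_1,\dots,\se_p\rangle$, shows that the general pole order is \eqref{eq:aS}. In particular it equals $\alpha_i$ for $S=w_\circ[i]$.

The map $x\mapsto(1-ux)^{-1}$ embeds $\mathcal O_T$ as a closed subvariety of $\mathcal N$ of dimension $L=\sum\alpha_i$. By Theorem~\ref{thm:kam}, this subvariety is the closure of one of the level sets. This gives the converse, and shows that the general pole orders satisfy \eqref{eq:plucker}.

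The sets in \eqref{eq:aS} include all chamber sets of the word $(s_{n-1}\cdots s_1)(s_{n-1}\cdots s_2)\cdots s_{n-1}$. A braid move changes one chamber set, whose value is then given by \eqref{eq:plucker}. So \eqref{eq:aS} and \eqref{eq:plucker} have a unique solution, namely the general pole orders.
\end{proof}

\begin{lem}\label{lem:column}
Let $g\in U(\mathcal K)$, and let $p<q$ lie outside $R\subset[n]$. Then
\[
a_{Rp}(g)+a_{Rq}(g)\ge a_R(g)+a_{Rpq}(g).
\]
By adding a $\mathcal K$-multiple of column $p$ to column $q$, we can change $a_{Rq}(g)$ to any integer that satisfies this inequality.
\end{lem}
\begin{proof}
Consider the span of the columns $Rpq$ modulo the span of the columns $R$, with the lattice induced by $\mathcal R^n$. The images $\eta_p,\eta_q$ of the two columns and their wedge have pole orders $a_{Rp}-a_R$, $a_{Rq}-a_R$ and $a_{Rpq}-a_R$. Both claims are clear in a lattice basis whose first vector is proportional to $\eta_p$.
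\end{proof}

\subsection{Coordinates on a Schubert cell}
The material here is the standard cluster structure on a Schubert cell; compare \cite{BFZ96,BFZ05}.

\begin{fact}\label{fact:form}
The matrix $(b_{jk})$ is unimodular, and $b_{jk}=-b_{kj}$ if $j$ or $k$ is mutable.
\end{fact}
\begin{proof}
The substitutions $A\mapsto t$ and $t\mapsto X$ are triangular with diagonal exponents $\pm1$. For mutable $j$ we have $b_{jj}=0$ and $b_{jj^+}=1=-b_{j^+j}$. Suppose $k<j$, $|i_k-i_j|=1$ and one of $j,k$ is mutable, and read $j^+=\infty$ for frozen $j$. Then $b_{jk}=1=-b_{kj}$ if $j<k^+<j^+$, and both vanish otherwise. All other entries in question are zero.
\end{proof}

Let $M_i(c)$ be the identity matrix with the block $\left(\begin{smallmatrix}c&-1\\1&0\end{smallmatrix}\right)$ in rows and columns $i,i+1$. Let $F_i(t)$ be the identity matrix with $t$ added in position $(i+1,i)$. Put $g_j=M_{i_1}(c_1)\cdots M_{i_j}(c_j)$. The map $c\mapsto g_LB$ identifies $\CC^L$ with the cell $C_v\coloneqq BvB/B$, and
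\begin{equation}\label{eq:columns}
g\se_{S_j}=\pm g_j\se_{[i_j]}\qquad\text{whenever }g\in U\text{ and }gvB=g_LB .
\end{equation}
From now on $A_j$ is the leading principal $i_j\times i_j$ minor of $g_j$. The leading principal $i\times i$ minor of $g_j$ is then $A(i,j)$. Let $C_v^\circ\subset C_v$ be the locus where the frozen $A_j$ are nonzero.

\begin{lem}\label{lem:cell}\leavevmode
\begin{enumerate}
\item We have $g_jB=F_{i_1}(t_1)\cdots F_{i_j}(t_j)B$.
\item The $A_j$ are distinct irreducible polynomials in $c$. Each $c_l$ is a Laurent polynomial in the $A_j$ with only mutable variables in the denominator, and $\bigwedge_j d\log A_j=\bigwedge_l dc_l\big/\prod_{j\notin J}A_j$.
\item For $j\in J$ we have $X_j=-1$ on $\{A_j=0\}$. Each $c_l$ is a polynomial in $A_j$, $(1+X_j)/A_j$ and the $A_k^{\pm1}$ with $k\ne j$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $i=i_j$, and suppose the upper triangular Gauss factor of $g_{j-1}$ has the block $\left(\begin{smallmatrix}p&q\\0&r\end{smallmatrix}\right)$ in rows and columns $i,i+1$. Multiplying by $M_i(c_j)$ produces the new lower factor $F_i(r/(pc_j+q))$. Diagonal Gauss entries are ratios of consecutive leading minors, so $r/(pc_j+q)=t_j$.

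(2) We have $A_j=A(i,j-1)c_j+A'$, where $A'$ is the minor of $g_{j-1}$ in rows $[i]$ and columns $s_i[i]$. By the Desnanot--Jacobi identity, a common factor of $A(i,j-1)$ and $A'$ would divide $A(i-1,j)A(i+1,j)$. This is impossible by induction, so $A_j$ is irreducible. The other assertions follow from this triangular form.

(3) The lower Gauss factor of $g_{j^+}$ is regular at the generic point of $\{A_j=0\}$. Its $(i+1,i)$ entry is the sum of the $t_l$ with $l\le j^+$ and $i_l=i$. Only $t_j$ and $t_{j^+}$ have poles there, so $t_j/t_{j^+}=-1$ on this divisor.

Hence the open set where $A_k\ne0$ for all $k\neq j$ maps birationally to the smooth variety $Y=\{A_jA_j'=1+X_j\}\subset(\CC^*)^{L-1}\times\CC^2$. The form $\bigwedge d\log A_k$ is regular and nowhere zero on both sides, so the map is \'etale, and therefore an open immersion. Its image contains $\{A_j\ne0\}$ and meets $\{A_j=0\}$. The latter divisor of $Y$ is irreducible, because the rows of $(b_{jk})$ are primitive. So the complement of the image has codimension at least two, and each $c_l$ extends to $Y$.
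\end{proof}

\subsection{Scattering diagrams and broken lines}\label{subsec:scattering}
For $d\in\NN^J$ put $|d|=\sum d_j$ and $d^\perp=\{Q\in\RR^L\mid\langle d,Q\rangle=0\}$. Let $\widehat R$ be the ring of series $\sum c_mz^m$, with $c_m\in\QQ$, supported on finitely many translates of $\NN^J$ in $\ZZ^L$. We call $|d|$ the \emph{degree} of the term $z^{P+d}$ of a series beginning with $z^P$.

A \emph{wall} is a convex rational polyhedral cone of codimension one in some $d^\perp$, with $d\in\NN^J$ primitive, together with a function $f\in1+z^d\QQ[[z^d]]$. It is \emph{outgoing} if the cone does not contain $d$. Crossing the wall from the side $\langle d,\cdot\rangle>0$ applies the automorphism $z^m\mapsto z^mf^{\langle d,m\rangle}$ of $\widehat R$. A \emph{scattering diagram} is a collection of walls, of which finitely many are nontrivial up to each degree. It is \emph{consistent} if the composite automorphism along a path depends only on the endpoints. Two diagrams are \emph{equivalent} if they give the same composites.

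A \emph{broken line} with initial exponent $P$ and generic endpoint $Q$ is a piecewise linear path $(-\infty,0]\to\RR^L$ ending at $Q$. Each linear piece carries a monomial $cz^m$ and has velocity $-m$, and the first monomial is $z^P$. At a bend on $d^\perp$, the monomial $cz^m$ is replaced by a term of $cz^mf^{|\langle d,m\rangle|}$, where $f$ is the product of the functions of the walls through the bend. The series $\vartheta_{P,Q}$ is the sum of the final monomials of all such broken lines, with $\vartheta_{0,Q}=1$.

\begin{thm}[{Gross--Hacking--Keel--Kontsevich \cite[Theorems 1.12, 1.13, 3.5]{GHKK}}]\label{thm:GHKK}
Up to equivalence, a unique consistent diagram $\mathfrak D$ is obtained from the walls $(e_j^\perp,1+z^{e_j})$, $j\in J$, by adding outgoing walls. Its wall functions can be taken to be positive integer powers of binomials $1+z^d$. The composite automorphism along a path from $Q$ to $Q'$ takes $\vartheta_{P,Q}$ to $\vartheta_{P,Q'}$.
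\end{thm}

The conventions of \cite{GHKK} are recovered by applying the matrix $(b_{jk})$ to all positions and exponents. Their injectivity assumption holds by Fact~\ref{fact:form}. All broken lines below are taken in $\mathfrak D$.

\section{Springer coefficients as counts of rational curves}\label{sec:curves}

\begin{defn}\label{def:solution}
Fix distinct \emph{punctures} $p_0,\dots,p_s\in\PP^1(\CC)$ and vectors $P_0,\dots,P_s\in\ZZ^L$. A \emph{solution}, over an algebraically closed extension of $\CC$, is a tuple $A=(A_1(u),\dots,A_L(u))$ of nonzero rational functions whose vector of orders at $p_k$ is $P_k$. At every other point of $\PP^1$, either all $A_j$ are finite and nonzero, or
\begin{equation}\label{eq:star}
\parbox{0.8\textwidth}{one mutable $A_j$ has a simple zero, the other $A_k$ are finite and nonzero, and $X_j=-1$.}\tag{$\star$}
\end{equation}
\end{defn}

By Lemma~\ref{lem:cell}, a solution defines a morphism from the punctured line to $C_v^\circ$.

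\begin{thm}\label{thm:springercurves}
If $a_{v[i]}\ne\alpha_i$ for some $i$, then $h^T_w=0$. Otherwise take $P_0,\dots,P_L$ as in Theorem~\ref{thm:main}, put $p_0=\infty$, and choose general $p_k,y_k\in\CC^*$ for $1\le k\le L$. Then $h^T_w$ is the number of solutions such that
\[
\Res_{u=p_k}X_j=y_k\qquad\text{whenever }k\ge1\text{ and }P_k=e_j .
\]
\end{thm}

We need two lemmas. For $x\in\overline{\mathbb O_\lambda}$, let $(1-ux)^{-1}=g_-g_0g_+$ be the Gauss decomposition. Let $\Delta_i(u)$ be the leading principal $i\times i$ minor of $(1-ux)^{-1}$, and $\chi_i(u)$ the $(i+1,i)$ entry of $g_-$. Call $x$ \emph{transverse} if $\deg\Delta_i=\alpha_i$ for all $i$ and $\Delta_1\cdots\Delta_{n-1}$ has simple roots. The \emph{polar data} of a transverse $x$ are the roots of each $\Delta_i$ together with the residues of $\chi_i$ at them.

\begin{lem}\label{lem:orbit}
A general $x\in\mathbb O_\lambda$ is transverse. A transverse $x$ is determined by its polar data, and general polar data occur.
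\end{lem}
\begin{proof}
Conjugating a fixed $x$ amounts to choosing a general pair of flags $E,E'$. For general $E$, the Pl\"ucker degrees of the curve $(1-ux)^{-1}E$ are the $\alpha_i$, by Fact~\ref{fact:minors}. By Kleiman transversality \cite{Kle74}, this curve meets the union of the Schubert divisors of a general $E'$ transversally, at smooth points, and away from $u=\infty$. This is the first claim.

Let $x,x'$ be transverse with the same polar data. Near a root of $\Delta_i$, only the $i$th subspace of the flag $g_-B$ leaves its big cell. So $g_-=g\,F_i(\chi_i)$ with $g\in U^-$ regular at the root, and likewise for $g_-'$. As $\chi_i'-\chi_i$ is regular there, so is $g'_-g_-^{-1}$.

The entries of $g_\pm$ are ratios of an $i\times i$ minor to $\Delta_i$, so $g_\pm$ and $g_\pm'$ are regular at $\infty$. Thus $g'_-g_-^{-1}$ is regular on $\PP^1$, and it equals $1$ at $u=0$. Hence $g'_-=g_-$. Also $g_0'=g_0$, since the $\Delta_i$ have the same roots and equal $1$ at $u=0$. So the polynomial matrix $(1-ux')(1-ux)^{-1}=(g_+')^{-1}g_+$ is regular at $\infty$, which gives $x=x'$. The last claim follows because $\dim\mathbb O_\lambda=2L$.
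\end{proof}

\begin{lem}\label{lem:lift}
A solution with the punctures and orders of Theorem~\ref{thm:springercurves} defines a polynomial curve $\gamma$ in $C_v$, and $\gamma(u)=(1-ux)^{-1}\gamma(0)$ for some $x\in\mathcal O_T$.
\end{lem}
\begin{proof}
The $A_j$ are polynomials of degrees $a_{S_j}$, and $\gamma$ is polynomial by Lemma~\ref{lem:cell}. Write $\gamma=gvB$ with $g\in U(\CC[u])$. By Corollary~\ref{cor:kam}, the numbers $a_S$ satisfy the inequality of Lemma~\ref{lem:column}. This says that no $t_j$ has a pole at $\infty$. Then Lemma~\ref{lem:cell}(1) and \eqref{eq:columns} give $a_{S_j}(g)=\deg A_j=a_{S_j}$ for $j\le L$.

For $j=L+1,\dots,\binom n2$ in turn, apply Lemma~\ref{lem:column} with $R=v_{j-1}[i_j-1]$, $p=v_{j-1}(i_j)$ and $q=v_{j-1}(i_j+1)$ to arrange that $a_{S_j}(g)=a_{S_j}$. Since $p$ precedes $q$ in $v_l$ for all $l<j$, this changes neither the earlier pole orders nor $gvB$. Corollary~\ref{cor:kam} now gives $g=k(1-ux')^{-1}$ with $k\in U(\mathcal R)$ and $x'\in\mathcal O_T$.

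Factor $g=g'k'$ with $g'\in\mathcal N$ and $k'\in U(\mathcal R)$. The matrix $(g')^{-1}=k'(1-ux')k^{-1}$ has at most a simple pole at $\infty$, so it equals $1-ux$ for some $x\in\mathfrak n$. For fixed $k$, the assignment $x'\mapsto x$ is a morphism $\mathfrak n\to\mathfrak n$. It preserves the elementary divisors of every lower right corner of $1-ux'$, and hence the Jordan types that define $\mathcal O_T$. So $x\in\mathcal O_T$. Finally, $(1-ux)\gamma(u)=k'vB$ is a polynomial curve in $C_v\cong\CC^L$ that is regular at $\infty$, so it is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:springercurves}]
Consider the map of irreducible varieties of dimension $2L$
\[
\phi\colon\mathcal O_T\times(U^-\cap BvB)\to\overline{\mathbb O_\lambda},\qquad(x,q)\mapsto q^{-1}xq .
\]
Via $(x,q)\mapsto q^{-1}B$, the fiber over a general $x_0$ is the intersection of a general translate of $\mathcal B_T$ with a dense open subset of $X^{w_\circ w}$. By Kleiman transversality it has $h^T_w$ points.

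To $(x,q)$ we attach the curve $\gamma(u)=(1-ux)^{-1}qB$ in $C_v$ and the polynomials $A_j(\gamma(u))$. If $x_0=\phi(x,q)$, then $\gamma=q(1-ux_0)^{-1}B$. So $A(i,L)$ is a constant multiple of the minor $\Delta_i$ of $x_0$, and $\sum_{i_j=i}t_j$ differs from $\chi_i$ by a constant. The only term of this sum involving $A_{j(i)}$ is $X_{j(i)}$. Hence, when the $A_j$ have simple and disjoint zeros, the zeros of the frozen $A_j$ and the residues of the $X_j$ there are the polar data of $x_0$.

A general pair $(x,q)$ gives the curve $g(1-ux')^{-1}vB$ with $g\in U$ and $x'\in\mathcal O_T$ general. The covectors $\se_{[i]}^*g$ with $g\in U$ span the dual of $\bigwedge^i\CC^n$. So $\deg A_j=a_{S_j}$, by \eqref{eq:columns} and Corollary~\ref{cor:kam}. Since $U$ acts transitively on $C_v$, Kleiman transversality shows that the zeros of the $A_j$ are simple and disjoint. By Lemma~\ref{lem:cell}(3), the zeros of the mutable $A_j$ satisfy \eqref{eq:star}.

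If $h^T_w\ne0$, then $\phi$ is dominant, so $a_{v[i]}=\deg\Delta_i=\alpha_i$ for all $i$. Now assume these equalities, and let $x_0$ have the general polar data $(p_k,y_k)$. Every point of $\phi^{-1}(x_0)$ is general, so it gives a solution. Distinct points give distinct solutions, because $qB=\gamma(0)$ determines $x=qx_0q^{-1}$.

Conversely, by Lemma~\ref{lem:lift} any solution with residues $y_k$ comes from a pair $(x,q)$; here $\gamma(0)$ is in the big cell because all $p_k\neq0$. Then $\phi(x,q)$ is transverse with the same polar data as $x_0$, so it equals $x_0$ by Lemma~\ref{lem:orbit}.
\end{proof}

\section{Counting curves by broken lines}\label{sec:counting}

Let $\Bbbk=\CC((\epsilon^{\RR}))$ be the algebraically closed field of Hahn series, with valuation $\nu$. The \emph{class} of $p\in\PP^1(\CC)$ is the set of points of $\PP^1(\Bbbk)$ that reduce to $p$. The \emph{profile} of a solution over $\Bbbk$ is $(m_0,\dots,m_s)$, where $m_k\in P_k+\NN^J$ is the total order of $A$ in the class of $p_k$. In this section the punctures and their orders are arbitrary, with $s\ge1$, and $o\in\PP^1(\CC)$ is a further point. For generic $Q$, the coordinates of $\epsilon^Q=(\epsilon^{Q_1},\dots,\epsilon^{Q_L})$ are algebraically independent over $\CC$.

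\begin{thm}\label{thm:curves}
Let $Q$ be generic and $\sum m_k=0$. The number of solutions with $A(o)=\epsilon^Q$ and profile $(m_0,\dots,m_s)$ is $\prod_k[z^{m_k}]\vartheta_{P_k,Q}$.
\end{thm}

\subsection{Curves through a generic point}

\begin{lem}\label{lem:free}
Let $A$ be a tuple of rational functions over $\Bbbk$ that defines a morphism from the punctured line to $C_v^\circ$. Suppose the coordinates of $\xi=A(o)$ are algebraically independent over $\CC$. Then $A$ is a solution for its own orders at the punctures. It is a reduced isolated point of the scheme of such solutions with value $\xi$ at $o$.
\end{lem}
\begin{proof}
Take $o=\infty$. Extend the derivations $\xi_i\,\partial/\partial\xi_i$ to derivations $\partial_i$ of $\Bbbk$, and let them act on coefficients. By Lemma~\ref{lem:cell}(2),
\begin{equation}\label{eq:jac}
\det(\partial_i\log A_j)=\det(\partial_ic_l)\Big/\prod_{j\notin J}A_j .
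\end{equation}
The right side is regular away from the punctures. The left side is regular at the punctures, since these are defined over $\CC$. So both sides are constant, and equal to their value $1$ at $o$. Thus $(\partial_ic_l)$ is invertible at every point of the punctured line.

Let $u_0$ be a zero of $A_j$ that is not a puncture. The matrix
\[
\partial_i\bigl(c_l(u_0)\bigr)=(\partial_ic_l)(u_0)+c_l'(u_0)\,\partial_iu_0
\]
has rank at least $L-1$. So $c(u_0)$ is the generic point of the hypersurface $\{A_j=0\}$. There no other $A_k$ vanishes, and $X_j=-1$. If the zero were multiple, differentiating $A_j(u_0)=0$ would give $(\partial_iA_j)(u_0)=0$ for all $i$. Then $dA_j$ would vanish at $c(u_0)$, contradicting irreducibility. So \eqref{eq:star} holds.

Let $\delta$ be a first-order deformation of the solution that fixes $\xi$. By Lemma~\ref{lem:cell}(3), the $\delta c_l$ are regular away from the punctures, while the $\delta\log A_j$ are regular at the punctures. Write $\delta\log A=\sum_i f_i(u)\,\partial_i\log A$. Cramer's rule and the argument for \eqref{eq:jac} show that each $f_i$ is constant. It vanishes at $o$, so $\delta=0$.
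\end{proof}

\subsection{Reciprocity}
For $c\in\Bbbk$ and $\rho\in\RR$, let $Q_A(c,\rho)\in\RR^L$ be the vector of valuations of the $A_j$ at a general point of the circle $\nu(u-c)=\rho$. It is piecewise linear in $\rho$, and its right derivative is the total order of $A$ in the disc $\nu(u-c)>\rho$.

\begin{lem}\label{lem:recip}
Let $m$ be the total order of $A$ in the disc $\nu(u-c)>\rho$.
\begin{enumerate}
\item If all zeros and poles of $A$ in the disc satisfy \eqref{eq:star}, then $\langle m,Q_A(c,\rho)\rangle=0$.
\item Suppose $\rho=0$ and that they satisfy \eqref{eq:star} except for one point $p$, where $A$ has order $e_j$ with $j$ frozen. Then $\langle m,Q_A(c,0)\rangle=\nu(\Res_pX_j)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let the zeros in the disc be $u_r$, of orders $e_{j_r}$, and write $A=H\prod_r(u-u_r)^{e_{j_r}}$. The valuation of $H$ on the disc is constant and equal to $Q_A(c,\rho)-\rho m$. Multiply together the values $X_{j_r}(u_r)$, using the residue at $p$ in case (2). By Fact~\ref{fact:form}, the powers of $u_r-u_{r'}$ cancel in pairs up to sign. So the product has valuation $\langle m,Q_A(c,\rho)-\rho m\rangle$. In case (1) the product is $\pm1$ and $\langle m,m\rangle=0$. In case (2) it is $\pm\Res_pX_j$.
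\end{proof}

\begin{lem}\label{lem:circles}
Suppose $A$ has order $P$ at $p\in\CC$, and all its other zeros and poles in the class of $p$ satisfy \eqref{eq:star}. Group them into circles $\nu(u-p)=\rho_i$, where $0<\rho_1<\dots<\rho_r$, with total orders $d_1,\dots,d_r$. Then $Q_A(p,\rho_i)\in d_i^\perp$. If $Q_A(p,0)$ is generic, the $\rho_i$ are determined by $Q_A(p,0)$, $P$ and the $d_i$.
\end{lem}
\begin{proof}
The first claim is the sum of Lemma~\ref{lem:recip}(1) over the open discs that make up the $i$th circle. Put $\rho_0=0$. On $[\rho_{i-1},\rho_i]$ write $Q_A(p,\rho)=Q_i+\rho\,m_i$, where $m_i=P+d_i+\dots+d_r$. If $Q_i$ is generic, then $\langle d_i,Q_i\rangle\ne0$, which forces $\rho_i=-\langle d_i,Q_i\rangle/\langle d_i,m_i\rangle$. As $\langle d_i,d_i\rangle=0$, the vector $Q_{i+1}=Q_i+\rho_id_i$ is the image of $Q_i$ under an invertible rational linear map. So it is again generic.
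\end{proof}

\begin{cor}\label{cor:classes}
Let $A$ be a solution and take $o=0$. If one of $\nu(A(0))$ and $Q_A(0,0)$ is generic, then they are equal, and all zeros and poles of $A$ lie in the classes of the punctures.
\end{cor}
\begin{proof}
Suppose $\nu(A(0))$ is generic. An innermost circle of zeros in the class of $0$ would put $\nu(A(0))$ in some $d^\perp$. So there are no such zeros, and $Q_A(0,0)=\nu(A(0))$. When $Q_A(0,0)$ is generic, Lemma~\ref{lem:recip}(1) excludes zeros from every class that contains no puncture.
\end{proof}

\subsection{The product formula}
For generic $Q$, put $\eta_{P,Q}\coloneqq\sum_{d\in\NN^J}n_d\,z^{P+d}$. Here $n_d$ is the number of solutions with punctures $0,1$ of orders $P,-P-d$, with $A(\infty)=\epsilon^Q$, and with all remaining zeros in the class of $0$. Note that $n_0=1$.

\begin{prop}\label{prop:product}
Theorem~\ref{thm:curves} holds with $\eta$ in place of $\vartheta$.
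\end{prop}
\begin{proof}
Take $o=\infty$, and put $d_k=m_k-P_k$. Choose a unimodular cone that contains $Q$ in its interior and whose interior misses every $d^\perp$ with $0<|d|\le\sum|d_k|$. The corresponding toric chart is an affine space $\mathbb A^L$, and $\epsilon^Q$ reduces to its origin.

\textit{The local varieties.} Fix $k$ and consider the tuples
\[
A(u)=\xi\,(u-p_k)^{P_k}\prod_{r}(u-u_r)^{e_{j_r}}\prod_{c}(u-q_c)^{E_c}.
\]
The $u_r$ are $|d_k|$ labelled zeros of total order $d_k$. There is one parameter $q_c\ne p_k$ for each other puncture and for each zero in another class, and $E_c$ is the corresponding order. Let $Z_k^\circ$ be the scheme of $(u_r,q_c,\xi)$ such that the $u_r$ are distinct from each other, from $p_k$ and from the $q_c$, and satisfy $X_{j_r}(u_r)=-1$. Let $Z_k$ be its closure when $\xi$ is allowed to range over $\mathbb A^L$.

Let $W_k$ be the irreducible locus where all $u_r=p_k$ and $\xi$ is the origin. Any point of $Z_k$ over the origin is the limit of an arc in $Z_k^\circ$ for which $\nu(\xi)$ is interior to the cone. By Lemma~\ref{lem:recip}(1), each $u_r$ tends to $p_k$ or to some $q_c$. So near $W_k$, the fiber of $Z_k$ over the origin is contained in $W_k$. On the other hand, $Z_k^\circ$ is cut out by $|d_k|$ equations. Hence near $W_k$ the variety $Z_k$ has pure dimension $\dim W_k+L$, the scheme $Z_k^\circ$ is a local complete intersection, and the fiber over the origin is $\mu_k[W_k]$ as a cycle, for some integer $\mu_k\geq0$.

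\textit{Gluing.} Intersect $\prod Z_k$ with the linear space $\Gamma$ on which all copies of $\xi$ agree and the parameters $q_c$ equal the punctures and zeros that they represent. The equations on the $q_c$ cut $\prod W_k$ transversally in one point. By associativity of intersection multiplicities \cite[Chapters 7--8]{Ful98}, the cycle $\Gamma\cdot\prod Z_k$ has local degree $\prod\mu_k$ over $\mathbb A^L$ at this point. This degree is the number, with multiplicity, of its $\Bbbk$-points over $\xi=\epsilon^Q$ that reduce to this point.

We claim that each such $\Bbbk$-point lies in $\prod Z_k^\circ$. Its $k$th component is a limit of $\Bbbk$-points of $Z_k^\circ$ in the valuation topology. By Lemma~\ref{lem:circles}, the values $\nu(u_r-p_k)$ at these points lie in a fixed finite set. So $u_r\ne p_k$ in the limit. On $Z_k^\circ$, the functions $c_l(A(u))$ have poles only at $p_k$ and the $q_c$, by Lemma~\ref{lem:cell}(3). This says that a polynomial is divisible by a power of $\prod(u-u_r)$, which is a closed condition.

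Thus the glued tuple defines a morphism from the punctured line to $C_v^\circ$. By Lemma~\ref{lem:free} it is a solution, which proves the claim, and it has multiplicity one. Forgetting the labels, the number of solutions with the given profile is $\prod_k\mu_k/d_k!$, where $d!=\prod_jd_j!$.

Finally, apply the same argument to a single $Z_k$, setting all $q_c$ equal to $p_k+1$. It shows that $\mu_k/d_k!=[z^{m_k}]\eta_{P_k,Q}$.
\end{proof}

\subsection{Wall-crossing}
Let $\mathcal H_D$ be the arrangement of the hyperplanes $d^\perp$ with $d\in\NN^J$ and $0<|d|\le D$.

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
By Proposition~\ref{prop:product} it suffices to show that $\eta_{P,Q}=\vartheta_{P,Q}$.

\textit{Step 1: changing $Q$ is an algebra automorphism.} For fixed $Q$, the $\eta_{P,Q}$ form a topological basis of $\widehat R$. Let $\Phi=\Phi_{Q,Q'}$ be the continuous linear bijection with $\eta_{P,Q}\mapsto\eta_{P,Q'}$. By Corollary~\ref{cor:classes} and Proposition~\ref{prop:product}, the constant term $\CT\prod_k\eta_{P_k,Q}$ counts all solutions with $A(o)=\epsilon^Q$. This is the size of a geometric generic fiber, so it does not depend on $Q$. Therefore
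\[
\CT\bigl(\Phi(f)\Phi(g)\Phi(h)\bigr)=\CT(fgh)=\CT\bigl(\Phi(fg)\Phi(h)\bigr).
\]
The pairing $\CT(fg)$ is nondegenerate, so $\Phi$ is multiplicative.

\textit{Step 2: the walls.} We work up to degree $D$. Call $P$ \emph{deep} in an open convex cone if $P+d$ lies in the cone for all $d\in\NN^J$ with $|d|\le D$. If $Q$ lies in that cone, then so does the whole path $Q_A(0,\rho)$, $\rho\ge0$, of any solution counted by $\eta_{P,Q}$ up to degree $D$.

If $Q$ and $Q'$ lie in one chamber of $\mathcal H_D$, Lemma~\ref{lem:circles} gives $\eta_{P,Q}=z^P=\eta_{P,Q'}$ for $P$ deep in that chamber. Such $P$ generate $\ZZ^L$, so $\Phi$ is the identity.

Next let $Q,Q'$ lie in adjacent chambers with common open facet $\mathcal F\subset d^\perp$, where $d$ is primitive and $\langle d,Q\rangle>0$. Take $P$ deep in the union of the two chambers and $\mathcal F$. Every circle of zeros has order in $\NN d$, so $\langle d,Q_A(0,\rho)\rangle$ has constant slope $\langle d,P\rangle$. If this slope is $0$, then $\eta_{P,Q}=z^P=\eta_{P,Q'}$; these $P$ generate $d^\perp\cap\ZZ^L$. If the slope is $1$, which is possible by unimodularity, then $\eta_{P,Q}=z^P$ and $\eta_{P,Q'}=z^Pf$ for a series $f$ in $z^d$. Hence $\Phi(z^m)=z^mf^{\langle d,m\rangle}$ for all $m$.

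As $D$ grows, the facets with their functions $f$ assemble into a scattering diagram. It is consistent because $\Phi_{Q',Q''}\Phi_{Q,Q'}=\Phi_{Q,Q''}$.

\textit{Step 3: the diagram is $\mathfrak D$.} If $d=e_j$, all zeros counted by $f$ belong to $A_j$. They solve the linear equation $\xi'u/(u-1)=-1$, where $\nu(\xi')=\langle e_j,Q'\rangle<0$. Its one root is in the class of $0$, so $f=1+z^{e_j}$.

Suppose now that the closure of $\mathcal F$ contains $d$, and that $f\ne1$. A solution counted by $f$ has a circle of zeros at a position in $\mathcal F$. By Lemma~\ref{lem:recip}(1), each open disc of this circle has total order in $\NN d$. Shrinking such a disc around its zeros moves the position in the direction $d$, so the position stays in $\mathcal F$. When the zeros separate, each smaller disc again has total order in $\NN d$. Continuing down to single zeros, we find $d=e_j$ for some $j$.

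So our diagram consists of the walls $(e_j^\perp,1+z^{e_j})$ and outgoing walls. By Theorem~\ref{thm:GHKK} it is equivalent to $\mathfrak D$.

\textit{Step 4: the series agree.} The difference $\eta_{P,Q}-\vartheta_{P,Q}$ now transforms by wall-crossing, so its part of lowest degree is independent of $Q$. Suppose this part contains $z^m$, and put $D=|m-P|>0$. Choose $Q$ in a chamber of $\mathcal H_D$ whose closure contains $m$. The ray $Q+\RR_{\ge0}m$ meets no hyperplane of $\mathcal H_D$. So there is no place for the outermost circle of a solution, or for the last bend of a broken line. Hence $z^m$ occurs in neither series, a contradiction.
\end{proof}

\section{Schubert positivity of Springer fiber components}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The vanishing statement is part of Theorem~\ref{thm:springercurves}. Otherwise, take the punctures of that theorem. For a solution over $\Bbbk$, let $y$ be its vector of residues, $\xi=A(0)$, and $\mathbf m$ its profile. The coordinates of $\epsilon^\omega$ are algebraically independent, so $h^T_w$ is the number of solutions with $y=\epsilon^\omega$.

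Lemma~\ref{lem:recip}(2) gives
\[
\nu(y_k)=\langle m_k,Q_A(0,0)\rangle\qquad(1\le k\le L).
\]
If $\nu(y)=\omega$, the genericity of $\omega$ forces $m_1,\dots,m_L$ to be linearly independent and $Q_A(0,0)=Q(\mathbf m)$ to be generic. With Corollary~\ref{cor:classes}, we see that the following conditions on a solution are equivalent.
\begin{enumerate}
\item[(a)] $\nu(y)=\omega$.
\item[(b)] The profile $\mathbf m$ is an index of the sum in Theorem~\ref{thm:main}, and $\nu(\xi)=Q(\mathbf m)$.
\end{enumerate}

Call two such solutions equivalent if the fields generated by their coefficients are isomorphic as valued fields over $\CC$, by an isomorphism matching the coefficients. Equivalent solutions have the same profile, since it is read from the Newton polygons of the $A_j$ at the punctures.

Fix an equivalence class, with field $\mathbb L$ and profile $\mathbf m$, and put $Q=Q(\mathbf m)$. The field $\mathbb L$ is finite over $\CC(y)$ by Theorem~\ref{thm:springercurves}, and over $\CC(\xi)$ by Lemma~\ref{lem:free}. All residue fields equal $\CC$, which has characteristic zero, so local degrees equal ramification indices. The class therefore contains exactly
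\[
\Bigl[\nu(\mathbb L^\times):\sum\ZZ\omega_k\Bigr]\text{ solutions with }y=\epsilon^\omega,\qquad
\Bigl[\nu(\mathbb L^\times):\sum\ZZ Q_j\Bigr]\text{ with }\xi=\epsilon^{Q}.
\]
Since $\omega_k=\langle m_k,Q\rangle$ and the form is unimodular, the first number is $|\det(m_1,\dots,m_L)|$ times the second. By Theorem~\ref{thm:curves}, the sum of the second numbers over all classes of profile $\mathbf m$ is $\prod_k[z^{m_k}]\vartheta_{P_k,Q}$. Summing over $\mathbf m$ completes the proof.
\end{proof}

\begin{eg}\label{eg:running}
Let $T$ have rows $123$ and $4$, and let $w=s_1$. Then $\alpha=(2,2,1)$ and $v=4312=s_3s_2s_1s_3s_2$. The chamber sets are $124,14,4,134,34$, and \eqref{eq:aS} gives them the values $1,2,2,1,2$. We have $J=\{1,2\}$ and
\[
X_1=\frac{A_4}{A_2},\qquad X_2=\frac{A_1A_5}{A_3A_4},\qquad(P_1,\dots,P_5)=(e_3,e_3,e_5,e_5,e_4).
\]
Put $\theta_j=\langle e_j,Q\rangle$ and $Y_j=z^{e_j}$. The diagram $\mathfrak D$ has one added wall, where $\theta_1=-\theta_2\ge0$, with function $1+Y_1Y_2$. In its five chambers we find
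\[
\begin{array}{l|l|l}
\text{chamber}&z^{-e_3}\vartheta_{e_3,Q}&z^{-e_5}\vartheta_{e_5,Q}\\\hline
\theta_1>0,\ \theta_2>0&1+Y_2+Y_1Y_2&1\\
\theta_1<0,\ \theta_2>0&1+Y_2&1\\
\theta_1<0,\ \theta_2<0&1&1+Y_2\\
\theta_1>0,\ \theta_1+\theta_2<0&1&1+Y_2+Y_1Y_2\\
\theta_2<0,\ \theta_1+\theta_2>0&1+Y_1Y_2&1+Y_2
\end{array}
\]
A nonzero determinant needs $m_1\neq m_2$ and $m_3\ne m_4$, so $Q(\mathbf m)$ must lie in the last chamber. There $\{m_1,m_2\}=\{e_3,e_3+e_1+e_2\}$ and $\{m_3,m_4\}=\{e_5,e_5+e_2\}$. Then $\sum m_k=0$ forces $m_0=P_0$ and $m_5=P_5$. This leaves four tuples, each of determinant $\pm1$, for which
\[
\theta_1+\theta_2=\pm(\omega_1-\omega_2),\qquad\theta_2=\pm(\omega_3-\omega_4).
\]
Exactly one of them has $Q(\mathbf m)$ in the last chamber, so $h^T_{s_1}=1$. For the other two tableaux of shape $(3,1)$ we have $a_{14}=1$, so the two bends by $e_2$ are unavailable and the coefficient is $0$. This agrees with the geometry: $\mathcal B_T$ is the projective line along which only $V_1$ moves.
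\end{eg}

\section{A rule that can be verified in polynomial time}\label{sec:sharpP}

Put $D=\sum_{j\in J}a_{S_j}\le n^3$. Only terms of degree at most $D$ enter Theorem~\ref{thm:main}, and we discard all others. By Step 2 above, the wall functions are then constant on the facets of $\mathcal H_D$. For nonzero $d\in\NN^J$ with primitive vector $\bar d$, define the \emph{factor}
\[
\psi_d\colon z^m\mapsto z^m(1+z^d)^{\langle\bar d,m\rangle}.
\]
We write products of factors as words, in the order in which they are crossed.

For $y\in\RR^L$, let $\Lambda_y=\{d\in\ZZ^J\mid\langle d,y\rangle=0\}$. Call $y$ a \emph{joint} if $\Lambda_y$ has rank two and the form is nonzero on it. The relation $d\prec d'\iff\langle d,d'\rangle>0$ then totally orders the directions, or \emph{slopes}, in $\Lambda_y\cap\NN^J$. A short path from the positive side of all these hyperplanes to the negative side can pass $y$ in two ways. One way crosses the \emph{incoming} half-walls, in the directions $+d$ from $y$, in decreasing order. The other crosses the \emph{outgoing} half-walls, in the directions $-d$, in increasing order. Consistency says that the two words have the same product. An increasing factorization is unique, as one sees by comparing terms of lowest degree.

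\begin{lem}\label{lem:two}
If $d\prec d'$, then $\psi_{d'}\psi_d=\psi_d\,C(d,d')\,\psi_{d'}$, where $C(d,d')$ is an increasing word in the factors $\psi_{pd+qd'}$ with $p,q\ge1$. The multiplicities of its letters can be computed in time polynomial in $n$.
\end{lem}
\begin{proof}
In the coordinates $\langle\bar d,\cdot\rangle$ and $\langle\bar d',\cdot\rangle$, the two factors are the initial walls of a rank two skew-symmetrizable cluster scattering diagram. By \cite[Theorem 1.13]{GHKK}, its other wall functions are positive integer powers of binomials $1+z^{pd+qd'}$. There the wall-crossings use primitive vectors of $\ZZ\bar d+\ZZ\bar d'$. These are positive multiples of primitive vectors of $\ZZ^J$, so the multiplicities in $C(d,d')$ are nonnegative integers.

They are found degree by degree, by composing $O(D^2)$ automorphisms of a truncated power series ring in two variables. A coefficient of degree $k$ is a polynomial of weighted degree $k$ in coefficients of lower degree, whose own coefficients have total size $n^{O(k)}$. By induction it has $O(k^2\log n)$ bits.
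\end{proof}

\subsection{Collection at a joint}
Start with a decreasing word of distinctly labelled factors, which we call the \emph{primary} letters. Among the letters not yet collected, take the leftmost one of smallest slope, say $\mathsf a$. Collect it by moving it left past all uncollected letters, using Lemma~\ref{lem:two}. When $\mathsf a$ passes $\mathsf b$, give the label $(\mathsf b,\mathsf a,c)$ to the $c$th letter of the inserted word. New letters have larger slope than $\mathsf a$, and there are finitely many slopes. So repeating this step ends with the increasing word.

Every label consists of a primary letter followed by a sequence of pairs $(\mathsf a_1,c_1),\dots,(\mathsf a_r,c_r)$. We define two orders on labels by simultaneous recursion.
\begin{itemize}
\item $\mathsf a<\mathsf a'$ if $\mathsf a$ has smaller slope, or if the slopes are equal and $\mathsf a\lhd\mathsf a'$.
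\item $\lhd$ compares the positions of the primary letters, and then compares the sequences lexicographically. Pairs are compared by $<$ and then by $c$, and the end of a sequence counts as larger than any pair.
\end{itemize}
New letters $(\mathsf b,\mathsf a,c)$ are inserted immediately to the left of $\mathsf b$. So, by induction on the steps, $\lhd$ is the left-to-right order of the uncollected letters and $<$ is the order of collection. This gives the following test.

\begin{fact}\label{fact:test}
The letter $(\mathsf b,\mathsf a,c)$ is created if and only if all of the following hold: $\mathsf a$ and $\mathsf b$ are letters; $\mathsf a\prec\mathsf b$ and $\mathsf b\lhd\mathsf a$; the letter $\mathsf b$ is primary or has the form $(\mathsf b',\mathsf a',c')$ with $\mathsf a'<\mathsf a$; and $c$ is a position in the word $C(d,d')$, where $\mathsf a$ and $\mathsf b$ label $\psi_d$ and $\psi_{d'}$.
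\end{fact}

\subsection{Trees}
A \emph{ray} is a pair $(y,d)$, with $0\ne d\in\Lambda_y\cap\NN^J$, such that every $d'\in\ZZ^J$ with $y+\RR d\subset(d')^\perp$ is parallel to $d$. If $y'=y+\rho d$, then the functional $\langle\cdot,d\rangle$ on $\Lambda_{y'}$ has kernel of rank one. So either $\Lambda_{y'}$ has rank one or $y'$ is a joint. At a joint $y'$, every nonzero $d'\in\Lambda_{y'}\cap\NN^J$ gives a ray $(y',d')$.

\begin{defn}
For a ray $(y,d)$, define the set $\mathcal T(y,d)$ by recursion on $|d|$. If $d=e_j$, it consists of a single leaf. Otherwise it consists of the non-primary letters $\psi_d$ created at the joints $y'=y+\rho d$ with $\rho>0$. The primary letters at $y'$ are the elements of the sets $\mathcal T(y',d')$ with $|d'|<|d|$, each labelling a factor $\psi_{d'}$. They are listed by decreasing slope, with ties broken lexicographically by their encodings.
\end{defn}

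We encode an element of $\mathcal T(y,d)$ as a binary tree. Each node records its vector in $\NN^J$, and each internal node also records its index $c$ and which of its children are primary. The joints need not be recorded, since each is the intersection of the current ray with the hyperplane of a child.

\begin{lem}\label{lem:trees}
Write the wall function at $y+\rho d$, for small $\rho>0$, as $\prod_k(1+z^{k\bar d})^{c_k}$. The exponent of $1+z^d$ is $|\mathcal T(y,d)|$.
\end{lem}
\begin{proof}
Induct on $|d|$, and move along the ray toward $y$. Far out, the ray lies in a facet whose closure contains $d$. There the exponent is $1$ if $d=e_j$ for some $j$, and $0$ otherwise. At each joint we pass from an incoming to an outgoing half-wall. By collection, the exponent increases by the number of letters $\psi_d$ that are created. These involve only incoming factors of smaller degree, which are counted by the sets $\mathcal T(y',d')$ by induction.
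\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharpP}]
Take the lexicographically first reduced word for $v$, and extend it to $w_\circ$. It is connected to the word in the proof of Corollary~\ref{cor:kam} by polynomially many commutation and braid moves, obtained by moving one wire of the wiring diagram at a time. So the $a_{S_j}$ are computed in polynomial time. If the vanishing condition of Theorem~\ref{thm:main} holds, there are no witnesses. Otherwise a witness consists of:
\begin{enumerate}
\item an index $\mathbf m$ of the sum, and an integer between $1$ and $|\det(m_1,\dots,m_L)|$;
\item for each $k$, the sequence of exponents of a broken line from $P_k$ to $m_k$ with endpoint $Q(\mathbf m)$;
\item for each bend, say at the point $y$ and from exponent $m$ to $m+d$, a set of pairs $(\mathsf t,i)$, listed in lexicographic order. Here $\mathsf t\in\mathcal T(y,d')$ for some $d'$ parallel to $d$, we have $1\le i\le|\langle\bar d,m\rangle|$, and the vectors $d'$ sum to $d$.
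\end{enumerate}
The bends are found by tracing back from $Q(\mathbf m)$, as in Lemma~\ref{lem:circles}. Genericity ensures that $\Lambda_y$ has rank one at each of them. By Lemma~\ref{lem:trees}, the number of choices in (3) is the coefficient acquired at the bend. So Theorem~\ref{thm:main} says that there are exactly $h^T_w$ witnesses.

The degree of a node is at least the sum of the degrees of its children. So the trees in a witness have at most $D$ leaves in total. By Lemma~\ref{lem:two}, each index $c$ has polynomially many bits. The conditions of Fact~\ref{fact:test} involve only comparisons between subtrees, of which there are polynomially many pairs.

It remains to check that the successive bends and joints lie at positive distances along their rays. Each of these points is obtained from $Q(\mathbf m)$ by at most $2D$ maps of the form $y\mapsto y-\frac{\langle d,y\rangle}{\langle d,m\rangle}m$, where $d$ and $m$ have polynomially bounded integer entries. So each distance is a rational linear form in $\omega$ of polynomial size. Take $\omega_k=\tau^k$ with $\tau$ transcendental. Only finitely many linear forms occur for a given $(T,w)$, so for large $\tau$ the sign of each is the sign of its last nonzero coefficient. Hence witnesses have polynomial length and can be checked in polynomial time.
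\end{proof}

Our rule is considerably less compact than the two-row rule, and we do not know a bijection between them.

\begin{question}
For two-row $\lambda$, can $\omega$ and the reduced word be chosen so that the terms of Theorem~\ref{thm:main} correspond directly to the reduced words of \cite[Theorem 6.1]{ST26a}?
\end{question}

The passage from nilpotent matrices to rational curves in Lemma~\ref{lem:orbit} is special to $\GL_n$, and our argument does not treat other groups.

\begin{question}
Is there a comparable rule for Springer fiber components in the other Lie types?
\end{question}

\end{document}
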